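\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S}
\newcommand{\mB}{\mathcal B}
\newcommand{\mD}{\mathcal D}
\newcommand{\mS}{\mathcal S}
\newcommand{\mV}{\mathcal V}
\newcommand{\mX}{\mathcal X}
\newcommand{\mY}{\mathcal Y}
\newcommand{\eps}{\varepsilon}
\newcommand{\Scal}{\mathrm{Scal}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title{Inverse Steklov problem on differential forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study inverse problems for the Dirichlet-to-Neumann operator $\Lambda$ on differential forms due to Belishev, Sharafutdinov and Karpukhin. We prove that $\Lambda$ on $p$-forms, known on any open piece of the boundary, determines a smooth compact Riemannian manifold of dimension $n\ge3$ up to isometry if $n\ne2p+2$, and up to conformal equivalence if $n=2p+2$. We then pass from the operator to its eigenvalues. For $n\ne4$ the Euclidean ball, and in fact every rotationally symmetric ball, is determined by its Steklov eigenvalues on forms among all Riemannian manifolds with the same Betti numbers. Finally, in dimension $2p+2$ we characterise the ball, up to conformal changes, by equality in a sequence of Hersch-Payne-Schiffer type inequalities.
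\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a compact Riemannian manifold of dimension $n$ with boundary. Two inverse problems are attached to its Dirichlet-to-Neumann map. The Calder\'on problem asks whether this operator determines $M$. The inverse Steklov problem asks whether its eigenvalues do.

For $n\ge3$ the first problem was solved for real-analytic metrics in~\cite{LU}, and for smooth metrics in the recent preprints~\cite{O1,O2}. The second has a negative answer in general, see the survey~\cite{CGGS}, and its basic case is the ball. The disk is determined by its Steklov eigenvalues among simply connected planar domains~\cite{W}, and the ball among domains in $\R^3$ with connected boundary~\cite{PS}. There are also results within the class of warped products~\cite{DKN}. Eigenvalue asymptotics only see the Taylor series of the metric at the boundary, so they cannot detect a perturbation in the interior. To our knowledge, no manifold of dimension $n\ge3$ was known to be determined by Steklov eigenvalues among all metrics on it.

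In the present paper we treat both problems for the operator $\Lambda$ on differential forms. It was introduced by Belishev and Sharafutdinov~\cite{BS} and put in self-adjoint form by Karpukhin~\cite{K}. We solve the Calder\'on problem for $\Lambda$ for smooth metrics in all degrees $p\le n-2$. We then use the duality between degrees $p$ and $n-2-p$ to show that for balls the eigenvalues already determine the operator.

\section{Main results}

\subsection{Notations}
Throughout, $M$ is a smooth compact connected orientable Riemannian manifold of dimension $n\ge3$ with nonempty smooth boundary $\Sigma$ and Betti numbers $b_k$. We write $i^*$ for the pull-back to $\Sigma$, $i_n$ for contraction with the outer unit normal, $\Delta=d\delta+\delta d$, and $\Omega^p_c$ for smooth compactly supported $p$-forms. We always assume $0\le p\le n-2$ and put
$$
q=p+1,\qquad p'=n-2-p.
$$
The ball $\{|x|<R\}\subset\R^n$ is denoted by $B_R$. Unmarked norms are $L^2$-norms.

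\subsection{Definition and basic properties}
Every $\phi\in\Omega^p(\Sigma)$ has an extension $\omega$ with $\Delta\omega=0$, $\delta\omega=0$, $i^*\omega=\phi$, and one sets $\Lambda\phi=i_nd\omega$. By Green's formula, any extension with $\delta d\omega=0$ gives the same $d\omega$. The operator $\Lambda$ vanishes on exact forms. On coclosed forms it is non-negative and self-adjoint with discrete spectrum~\cite[Theorem 2.3]{K}. We denote its {\em non-zero} eigenvalues by
$$
0<\sigma_1^{(p)}\le\sigma_2^{(p)}\le\ldots,
$$
and the eigenvalues of the Hodge Laplacian on coexact $p$-forms of $\Sigma$ by $0<\lambda_1^{(p)}\le\lambda_2^{(p)}\le\ldots$. If $n=2p+2$, then $\Lambda$ is invariant under conformal changes with factor $1$ on $\Sigma$.

\subsection{Main results}
Our first theorem says that this invariance is the only obstruction to recovering the metric.

\begin{theorem}\label{Calderon}
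Suppose that the boundaries of $M_1$ and $M_2$ share a nonempty connected open set $\Gamma$, and that for some $p$ one has $\Lambda_1\phi=\Lambda_2\phi$ on $\Gamma$ for all $\phi\in\Omega^p_c(\Gamma)$. Then there is a diffeomorphism $\Phi\colon M_2\to M_1$ equal to the identity on $\Gamma$ such that
\begin{itemize}
\item[(a)] if $n\ne2p+2$, then $\Phi$ is an isometry;
\item[(b)] if $n=2p+2$, then $\Phi$ is conformal with factor $1$ on $\Gamma$.
\end{itemize}
\end{theorem}

The case $p=0$ is the problem solved in~\cite{O1}. For $p\ge1$ Jin and Wang~\cite{JW} obtained this conclusion for real-analytic metrics and for metrics with harmonic curvature. Earlier, analytic metrics were recovered from the full Cauchy data of harmonic forms in~\cite{KLU}.

The other two theorems involve eigenvalues only. A {\em rotationally symmetric ball} is a ball with a smooth metric $dr^2+f(r)^2g_{\Sph^{n-1}}$. Geodesic balls in Euclidean, spherical and hyperbolic space are examples.

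\begin{theorem}\label{Ball}
Let $B$ be a rotationally symmetric ball of dimension $n\ge3$, $n\ne4$. Suppose that $M$ has the Betti numbers of a ball and that
$$
\sigma_k^{(p)}(M)=\sigma_k^{(p)}(B)\qquad\text{for all }k\ge1,\ 0\le p\le n-2.
$$
Then $M$ is isometric to $B$. For $n=4$ the same holds if $\Sigma$ is conformal to the round sphere.
\end{theorem}

Note that for $n\ne4$ nothing is assumed about the metric of $M$ or of $\Sigma$.

\begin{theorem}\label{Equality}
Let $n=2p+2\ge4$ and $b_{p+1}=0$. Then for every $m$
\begin{equation}\label{HPSmid}
\prod_{k=1}^m\bigl(\sigma_k^{(p)}\bigr)^2\le\prod_{k=1}^m\lambda_k^{(p)}.
\end{equation}
Equality holds for all $m$ if and only if there is a conformal diffeomorphism of $M$ onto a Euclidean ball which is an isometry on the boundary.
\end{theorem}

Inequality~\eqref{HPSmid} follows easily from the method of conjugate harmonic forms~\cite{HPS,YY,K}. The content of the theorem is the case of equality.

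\subsection{Discussion}
Karpukhin~\cite[Section 2.5]{K} proposed $p$-forms in dimension $2p+2$ as an analogue of the Steklov problem on surfaces. He conjectured that equality in finitely many of his Hersch-Payne-Schiffer inequalities characterises the ball. As Chen, Huang and Liao~\cite{CHL} pointed out, such a statement can only hold up to conformal changes. Theorem~\ref{Equality} is a characterisation of this kind. It uses infinitely many equalities, and we do not decide whether finitely many suffice. We also leave open whether Theorem~\ref{Ball} holds without the assumption on Betti numbers, or without the extra assumption for $n=4$.

The proof of Theorem~\ref{Calderon} follows the scheme of~\cite{O1,O2}. One continues a kernel in two variables, represents the resulting transfer of solutions by densities on shrinking spheres, bounds these densities, and applies a finite type argument to their moments. Those papers start from the Green kernel of an elliptic operator, which $\Lambda$ does not provide. As observed in~\cite{JW}, it provides the more singular kernel of the projection onto exact forms. We therefore prove a continuation theorem for kernels of arbitrary order whose symbol need not be invertible, Theorem~\ref{Continuation}. The proof is given in full and no result of~\cite{O1,O2} is used. From~\cite{JW} we quote boundary determination, and we borrow the idea of detecting the boundary by a drop of rank. Theorem~\ref{Ball} needs Theorem~\ref{Calderon} only for $p=0$, while Theorem~\ref{Equality} needs a non-compact version of it in the middle degree.

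\subsection{Organisation of the paper}
Section~\ref{prelim} collects the analytic tools and Section~\ref{cont} contains the continuation theorem. Theorems~\ref{Calderon}, \ref{Equality} and~\ref{Ball} are proved in Sections~\ref{proofC}, \ref{proofE} and~\ref{proofB} respectively.

\section{Preliminaries}\label{prelim}

\subsection{Operators of Laplace type}\label{Laplace}
An operator $P=g^{ij}\partial_i\partial_j+b^j\partial_j+c$ on vector-valued functions is of {\em Laplace type} if $g$ is a smooth metric and $b^j,c$ are smooth real matrices. Put $\Delta_0=\sum\partial_j^2$. We call a function $\rho$ a {\em weight} for $g$ at a point if $d\rho\ne0$ and $\nabla^2\rho$ has positive trace on every $2$-plane containing $\nabla\rho$. This condition is open and conformally invariant. For $u$ supported in a compact set on which $\rho$ is a weight and for large $t$, one has the Carleman estimate~\cite[Chapter XXVIII]{Ho}
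\begin{equation}\label{Carleman}
t^3\|e^{t\rho}u\|^2+t\|e^{t\rho}du\|^2\le C\|e^{t\rho}Pu\|^2.
\end{equation}
The matrix lower order terms are absorbed by the left hand side. This estimate implies unique continuation. If $X$ is connected, $X_0\subset X$ is nonempty and open, and $X'\Subset X$, it also gives $\alpha>0$ such that
\begin{equation}\label{Holder}
\|u\|_{X'}\le C\|u\|_{X_0}^\alpha\|u\|_X^{1-\alpha}\qquad\text{whenever }Pu=0\text{ on }X.
\end{equation}
The constants are stable under $C^\infty$-small perturbations of $P$.

Let $I_k$ be the set of multi-indices with $|\beta|\le k$ and $\beta_n\le1$. The equation $Pu=0$ expresses the $k$-jet of $u$ through $\partial^\beta u$, $\beta\in I_k$. Hence an operator of order $k$ acts on solutions as $\sum_{\beta\in I_k}c_\beta\partial^\beta$, which we call its {\em normal form}. We write $c_\ell(\zeta)=\sum_{|\beta|=\ell}c_\beta\zeta^\beta$. Its entries lie in the span $R_\ell$ of the monomials of degree $\ell$ with $\beta_n\le1$, and such polynomials are multiplied modulo $g^{ij}\zeta_i\zeta_j$.

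Let $P$ be close to $\Delta_0$ in $C^\infty(\overline B_6)$. Denote by $\mV_k$ the space of solutions on $B_6$ whose boundary values are those of harmonic polynomials of degree at most $k$. By perturbation, $u\mapsto(\partial^\beta u(x))_{\beta\in I_k}$ is an isomorphism on $\mV_k$, and its inverse is bounded in $C^\infty$ as a function of $x$. So every formal $k$-jet of a solution is realised in $\mV_k$, and a normal form of order $k$ is recovered from its action on $\mV_k$. After a dilation this applies to any $P$ in a small ball.

\begin{lemma}\label{finite}
Let $A_0=\sum A^j\partial_j$ have constant coefficients, with $\sum A^j\xi_j$ injective for all $\xi\in\mathbb C^n\setminus0$. There is $k_0$ with the following property. Let $A$ be a first order operator $C^\infty$-close to $A_0$, and let $c$ vanish to infinite order at one end of a segment $I$ of bounded length. Then for $k\ge k_0$
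$$
\sup_I\sum_{|\beta|\le k}|\partial^\beta c|\le C_k\sup_I\sum_{|\beta|\le k}|\partial^\beta Ac|.
$$
\end{lemma}
\begin{proof}
By the Nullstellensatz, the ideal of maximal minors of the symbol contains all monomials of some degree $k_0$. By Cramer's rule, for $|\beta|=k\ge k_0$ one has $\partial^\beta=Q_\beta A_0$ with $Q_\beta$ of order $k-1$. Replace $A_0$ by $A$ and absorb the small error of order $k$. The derivatives of $c$ of order $k$ are then bounded by lower ones and by derivatives of $Ac$. Now apply Gronwall's inequality.
\end{proof}

\subsection{Separate solutions}
Let $P_1,P_2$ be of Laplace type with metrics $g_1,g_2$. A matrix function $K(x,y)$ is a {\em separate solution} if the transpose $P_1^t$ annihilates its rows as functions of $x$, and $P_2$ annihilates its columns as functions of $y$. The sum of the two equations is of Laplace type, so unique continuation and interior estimates hold for $K$. The next lemma adapts a classical argument for separately analytic functions~\cite{Z}, cf.~\cite[Section 3]{O2}.

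\begin{lemma}\label{cross}
Let $X_0,X'\subset X$ and $Y_0,Y'\subset Y$ be open sets. Suppose that~\eqref{Holder} holds for $P_1^t$ and the first triple with exponent $\alpha_1$, and for $P_2$ and the second triple with exponent $\alpha_2$, where $\alpha_1+\alpha_2>1$. Let $K$ be a separate solution in $L^2((X_0\times Y)\cup(X\times Y_0))$. Then there is a separate solution on $X'\times Y'$ of norm at most $C\|K\|$ which equals $K$ on the common domain.
\end{lemma}
\begin{proof}
Let $\mathsf R$ be the restriction to $X_0$, acting on $L^2$-solutions of $P_1^tu=0$ on $X$. For $j\ge0$ let $E_j$ be the spectral projection of $(\mathsf R^*\mathsf R)^{1/2}$ for $(e^{-j-1},e^{-j}]$. Then $J_j=(\mathsf R^*\mathsf R)^{-1}E_j\mathsf R^*$ has norm at most $e^{j+1}$, and $J_j\mathsf R=E_j$. Put $K_j(\cdot,y)=J_j(K(\cdot,y)|_{X_0})$ and assume $\|K\|=1$. This is a separate solution of norm at most $e^{j+1}$ on $X\times Y$ and at most $1$ on $X\times Y_0$. Using~\eqref{Holder} in $x$ and then in $y$, we get
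$$
\|K_j\|_{X'\times Y'}\le Ce^{-\alpha_1j}\|K_j\|_{X\times Y'}\le Ce^{(1-\alpha_1-\alpha_2)j}.
$$
So $\sum K_j$ converges on $X'\times Y'$. It equals $K$ for $y\in Y_0$, because elements of $\ker\mathsf R$ vanish on $X'$. On $X_0\times Y$ the series converges to the projection of $K$ onto the closure of the range of $\mathsf R$. The remainder solves the equation in $y$ and vanishes for $y\in Y_0$, hence also for $y\in Y'$.
\end{proof}

We call a function $F(x,y)$ {\em admissible} at $(x_0,y_0)$ if near this point
$$
F\ge F(x_0,y_0)+\rho_1(x)+\rho_2(y),
$$
where $\rho_1,\rho_2$ are weights for $g_1,g_2$ vanishing at $x_0,y_0$.

\begin{lemma}\label{sweep}
Let $\mS$ be a closed subset of an open set $Z\subset\R^{2n}$, let $F\in C^\infty(Z)$, and put $Z_t=(Z\setminus\mS)\cup\{F>t\}$. Assume that
\begin{itemize}
\item[(i)] $\mS\cap\{F\ge t_0\}$ is compact and $F$ is admissible on it;
\item[(ii)] each $z\in\partial\mS\cap\{F\ge t_0\}$ has arbitrarily small neighbourhoods $V$ such that $V\setminus\mS$ is connected and meets $\{F>F(z)\}$.
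\end{itemize}
Then every separate solution $K$ on $Z\setminus\mS$ extends to $Z_{t_0}$. The same holds for all operators $C^\infty$-close to $P_1,P_2$, and locally uniform bounds for $K$ give locally uniform bounds for the extension.
\end{lemma}
\begin{proof}
Let $z=(x_0,y_0)\in\mS$ and $F(z)=t\ge t_0$. Take coordinates centred at $x_0$ with $\rho_1=x_n$. For small $\vartheta,\varrho>0$ the function $\rho=x_n-\vartheta|x|^2$ is a weight on $B_{2\varrho}$. For much smaller $w>0$ put
$$
X=\{|x'|<\varrho,\ -w<x_n<2w\},\quad X_0=X\cap\{x_n>w+w^3\},\quad X'=X\cap\{\rho>-w^3\}.
$$
Choose a cut-off in $C_c^\infty(X\cap\{x_n<w+4w^3\})$ equal to $1$ for $|x'|<\varrho/2$, $-w+w^3<x_n<w+3w^3$. Its derivatives are supported in the union of a compact subset of $X_0$ on which $\rho\le w-\vartheta w^2/2$ and a compact subset of $X$ on which $\rho\le-w-\vartheta w^2/2$. Therefore~\eqref{Carleman} and interior estimates give~\eqref{Holder} with
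$$
\alpha=\frac{w+\vartheta w^2/2-w^3}{2w}>\frac12.
$$
Do the same in $y$ with the same $w$. On $(X_0\times Y)\cup(X\times Y_0)$ one has $F\ge t+w^3$. So if $K$ is defined on $Z_{t+\eta}$ with $\eta<w^3$, then Lemma~\ref{cross} gives a separate solution $K_z$ on the neighbourhood $X'\times Y'$ of $z$.

By a box we mean a neighbourhood of $z$ obtained by moving a small ball in $\{F=t\}$ along the flow of $\nabla F/|\nabla F|^2$ for a fixed short time in both directions. The segment $x'=y'=0$, $0<x_n=y_n<2w$ lies in $X'\times Y'$ and in $\{F>t\}$. It joins $z$ to the set where $K_z=K$. Hence for small $\eta$ unique continuation gives $K_z=K$ on the part $\{F>t+\eta\}$ of a box. By (ii), after decreasing $\eta$ we get $K_z=K$ on $V_z\cap Z_{t+\eta}$ for a smaller box $V_z$.

Cover $\mS\cap\{F=t\}$ by finitely many $V_z$. For small $\eta$ they cover $\mS\cap\{F\ge t_0,\ |F-t|\le\eta\}$, and every component of $V_z\cap V_{z'}$ meets $\{F>t+\eta\}$. So the $K_z$ agree with each other and extend $K$ from $Z_{t+\eta}$ to $Z_{\max(t-\eta,t_0)}$. Here $\eta$ does not depend on $K$, so finitely many such steps lead from $\max_{\mS}F$ to $t_0$. They involve finitely many inequalities~\eqref{Holder}, which gives the last assertion.
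\end{proof}

\begin{lemma}\label{distance}
Let the distance function $F$ of a metric $\hat g$ be smooth near $(x_0,y_0)$, with $F(x_0,y_0)\ge t_0>0$. Suppose that the sectional curvature is at most $-\kappa$ along the minimising geodesic, where $0<\kappa\le1$. Let $g_1$ be conformal to $\hat g$, and let $g_2$ be conformal to a metric $\hat g'$ with $|\hat g'-\hat g|\le c$ and $|\nabla\hat g'|\le c\kappa$ at $y_0$, measured in $\hat g$. If $c=c(t_0,n)$ is small, then $F$ is admissible at $(x_0,y_0)$.
\end{lemma}
\begin{proof}
By the second variation formula,
$$
\nabla^2F\bigl((v_1,v_2),(v_1,v_2)\bigr)\ge\int\bigl(|J'|^2+\kappa|J|^2\bigr)\ge4c'\kappa\bigl(|v_1^\perp|^2+|v_2^\perp|^2\bigr).
$$
Here $J$ is the normal Jacobi field with end values $v_i^\perp$, and $c'=c'(t_0)>0$. Let $\rho_1,\rho_2$ have the partial gradients of $F$ as their gradients, and let their Hessians be $c'\kappa(2|v^\perp|^2-|v^\parallel|^2)$. Then $F-\rho_1-\rho_2$ has a strict local minimum. Both functions are weights for $\hat g$, with trace $c'\kappa$. For small $c$ the function $\rho_2$ is also a weight for $\hat g'$.
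\end{proof}

\subsection{Projection onto exact forms}
Let $X$ be a connected Riemannian manifold without boundary. Denote by $\Pi$ the orthogonal projection of $L^2\Omega^q(X)$ onto the closure of $d\Omega_c^p(X)$. For $f\in\Omega_c^q(X)$ one has
\begin{equation}\label{Pi}
d\Pi f=0,\qquad\delta\Pi f=\delta f,\qquad\Delta\Pi f=d\delta f=\Pi\Delta f.
\end{equation}
So $\Pi f$ is smooth, and the kernel of $\Pi$ is harmonic in each variable off the diagonal. Since $\|\Pi\|\le1$, interior estimates in both variables bound the kernel locally by $C|x-y|^{-n}$. Fix a nonempty open set $W_0\subset X$ and define $e_x(f)=\Pi f(x)$ for $f\in\Omega^q_c(W_0)$.

\begin{lemma}\label{eval}
{\rm(a)} For $x\ne x'$ the map $(e_x,e_{x'})$ is onto $\bigwedge^qT_x^*X\oplus\bigwedge^qT_{x'}^*X$.

{\rm(b)} Let $X$ be the interior of a compact manifold with boundary. Then $\Pi f=d\omega$, where $\omega$ is smooth up to the boundary and $i^*\omega=0$. At a boundary point $e_x$ is neither onto nor zero.
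\end{lemma}
\begin{proof}
(a) Suppose that the distribution $s=\theta\delta_x+\theta'\delta_{x'}$ annihilates the image. Then $\Pi s$, defined by transposition, vanishes on $W_0$ and satisfies $\Delta\Pi s=d\delta s$. By unique continuation it is supported at $x,x'$. Comparing the terms of highest order at $x$ gives $\xi\wedge i_\xi\theta=|\xi|^2v$ for a constant form $v$. Then $\xi\wedge v=0$ for all $\xi$, so $v=0$ because $q<n$. Hence $i_\xi\theta=0$ for all $\xi$, and $\theta=0$. Likewise $\theta'=0$.

(b) The first claim is the Hodge-Morrey-Friedrichs decomposition~\cite{S}. It gives $i^*\Pi f=0$, so $e_x$ is not onto. Suppose that $e_x=0$. By~\eqref{Pi} the distribution $f\mapsto\Pi f(x)$ on $X$ is harmonic, so it vanishes identically. Take boundary normal coordinates centred at $x$ and orthonormal there. For $f\in\Omega^q_c(\R^n_+)$ put $F_\eps(y)=\Pi(f(\cdot/\eps))(\eps y)$, where the dilations act on coefficients. These forms are bounded in $L^2$. By elliptic estimates for the relative boundary conditions, a subsequence converges locally smoothly up to the boundary to some $F\in L^2(\R^n_+)$ with
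$$
dF=0,\qquad\delta F=\delta f,\qquad i^*F=0,\qquad F(0)=0.
$$
Let $\mathsf r$ be the reflection in the boundary. The odd extension of $F$ is $\Pi_{\R^n}(f-\mathsf r^*f)$, since their difference is harmonic and square integrable. So the normal part of $\Pi_{\R^n}f(0)$ vanishes for all $f$. This contradicts (a).
\end{proof}

\section{Continuation theorem}\label{cont}

\begin{theorem}\label{Continuation}
Let $U\subset\R^n$, $n\ge3$, be an open ball and let $o\in\partial U$. Suppose that the following are given in a neighbourhood of $o$.
\begin{itemize}
\item[(i)] Operators $P_1,P_2$ of Laplace type which coincide on $U$.
\item[(ii)] A differential operator $D$ of order $m$ whose principal symbol $\mathsf s(\zeta)$ at $o$ is a non-zero matrix for every non-zero complex null covector $\zeta$.
\item[(iii)] A separate solution $K$ on $\{x\ne y:\ x\in U\text{ or }y\in U\}$ such that $|K|\le C|x-y|^{2-n-m}$ and
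$$
\int K(x,y)P_1u(x)\,dx=Du(y)
$$
whenever $y\in U$, $u\in C_c^\infty$, and $P_1u=0$ near $y$.
\end{itemize}
Then there is a change of the variable $y$ near $o$, equal to the identity on $U$, after which the following holds near $o$. The metric $g_2$ is conformal to $g_1$, and there is a differential operator $\mD$ of order $m$ such that $P_1u=0$ implies $P_2\mD u=0$ and $(\mD u-Du)|_U=0$.
\end{theorem}

The proof occupies the rest of this section. Make $g_1(o)$ Euclidean by an affine map, dilate by $1/\eps$, and multiply $P_i$, $D$, $K$ by the corresponding powers of $\eps$. We may arrange that $o=(0,\ldots,0,1)$, that $B_1\subset U$, and that the convex sets $U$ exhaust $\{x_n<1\}$ as $\eps\to0$. The bound on $K$ is preserved, while $P_i\to\Delta_0$ and $D\to\mathsf s(\partial)$ locally in $C^\infty$. All constants below are independent of small $\eps$.

\subsection{First extension}\label{first}
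We claim that for every $t>0$ and all small $\eps$, the kernel $K$ extends from $\{|x|<1\text{ or }|y|<1\}$ to
\begin{equation}\label{firstset}
\{|x|<6,\ |y|<3,\ |x-y|>t\}
\end{equation}
with bounds independent of $\eps$.

For large $R$ let $X=\{R/2<|x|<3R\}$ and $X'=\{R<|x|<2R\}$, and let $X_0$ be the ball of radius $R/4$ centred at $-\frac32Ro$. Let $Y=B_{R/4}$, and let $Y_0$, $Y'$ be the balls centred at $-Ro/20$ of radii $R/20$ and $R/20+\vartheta R$. By scaling, the exponents in~\eqref{Holder} do not depend on $R$ once $\eps$ is small. The weight $|y+Ro/20|^{-2}$ in~\eqref{Carleman} shows that $\alpha_2\to1$ as $\vartheta\to0$. Fix $\vartheta$ with $\alpha_1+\alpha_2>1$. Lemma~\ref{cross} extends $K$ to $X'\times B_{\vartheta R}$, and by unique continuation the extension equals $K$ for $|y|<1$. In the same way $K$ extends to $B_{\vartheta R}\times X'$.

Let $F$ be the distance function of the complete conformal hyperbolic metric on $\{|x|>1/2\}\cup\{\infty\}$. Choose $t_0>0$ with $F>2t_0$ on the part of~\eqref{firstset} where $|x|,|y|\ge1$. Then choose $R$ so large that $\{|x|\ge\vartheta R\}$ has hyperbolic diameter less than $t_0/2$. Put
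$$
Z=\{1/2<|x|,|y|<2R,\ F>t_0/2\},\qquad\mS=Z\cap\{1\le|x|,|y|\le R\}.
$$
If one variable of a point of $Z$ has modulus greater than $R$, then the other lies in $B_{\vartheta R}$. So $K$ is defined on $Z\setminus\mS$. By Lemma~\ref{distance}, $F$ is admissible for the limit operators. Condition (ii) of Lemma~\ref{sweep} holds because one can leave $\mS$ in one variable while increasing $F$ with the other. That lemma proves the claim.

\subsection{Choice of coordinates}
For a solution $u$ of $P_1u=0$ define
$$
Tu(y)=\int K(x,y)P_1(\chi u)(x)\,dx.
$$
Here the cut-off $\chi$ is supported in the domain of $u$ and equals $1$ near a closed ball about $y$ outside which $K(\cdot,y)$ is defined. The result does not depend on $\chi$, and $P_2Tu=0$. If $u$ is a solution on $B_6$, then $Tu$ is defined on $B_3$ with uniform bounds, and $Tu=Du$ on $U\cap B_3$ by unique continuation. If $u$ converges to a harmonic polynomial $u_0$ as $\eps\to0$, then $Tu\to\mathsf s(\partial)u_0$ locally in $C^\infty$. Indeed, every limit is harmonic and equals $\mathsf s(\partial)u_0$ on $B_1$.

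Let $\mV_k$ be the spaces of Section~\ref{Laplace} for $P_1$. Define matrices $c_\beta(x,y)$ by
$$
Tu(y)=\sum_{\beta\in I_{m+1}}c_\beta(x,y)\partial^\beta u(x),\qquad u\in\mV_{m+1}.
$$
By Taylor's formula, $c_m\to\mathsf s(\zeta)$ and $c_{m+1}\to((y-x)\cdot\zeta)\mathsf s(\zeta)$ as $\eps\to0$. Since $n\ge3$, the ring $\mathbb C[\zeta]/(\zeta\cdot\zeta)$ is a domain, so multiplication by $\mathsf s$ is injective on each $R_\ell$. Fix a complement $\mathcal W$ of $R_1\mathsf s$ in the space of matrices with entries in $R_{m+1}$. By the implicit function theorem, the condition $c_{m+1}(x,y)\in\mathcal W$ defines a diffeomorphism $y\mapsto x(y)$ which tends to the identity in $C^\infty$. It is the identity on $U$, since $D$ has order $m$.

From now on we use $x(y)$ as the new variable $y$. We put $c_\beta(y)=c_\beta(y,y)$ and $\mD=\sum c_\beta\partial^\beta$. Then
$$
\mD=T\text{ on }\mV_{m+1},\qquad c_{m+1}\in\mathcal W,\qquad c_{m+1}=0\text{ on }U,
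$$
and on $U$ the operator $\mD$ is the normal form of $D$.

On $\{1/3<|y|<5/2\}$ we use the metric $g=|y|^{-4}g_1$. Its limit is flat, with $\nabla^2|y|^{-2}=2g$, so we may assume $\nabla^2|y|^{-2}\ge g$. Balls of $g$ are denoted by $B(y,r)$. A positive multiple of $g_2^{-1}$ has the form $g^{-1}+h$ with $h$ trace-free, and $h=0$ on $U$. We have to show that $h$, $c_{m+1}$ and $T-\mD$ vanish near $o$.

\subsection{Densities on spheres}\label{spheres}
For large $\tau$ and $s\in[1/4,1/2]$ put
\begin{equation}\label{radius}
r=e^{-\psi}=\tau^{-\gamma}\exp\bigl(-\tau(|y|^{-2}-s)\bigr),\qquad\Omega'=\{|y|>1/2,\ |y|^{-2}>s-3/\tau\}.
\end{equation}
The integer $\gamma\ge100$ depends only on $n$ and $\mathsf s$ and is fixed in Section~\ref{induction}. On $\Omega'$ one has $\tau\le2r^{-1/100}$ and $\nabla^2\psi\ge\tau g$.

Fix an orthonormal frame $e_j$. It identifies the unit tangent spheres with $\Sph^{n-1}$. We identify spherical harmonics with homogeneous harmonic polynomials $v(z)$. Let $N$ act as $\ell$ in degree $\ell$, put $N_+=N+1$, and let $a_j=\partial/\partial z_j$. On each sphere we use the inner product
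$$
(v,w)=\int_{\Sph^{n-1}}\bigl((2N+n-2)v\bigr)\,w.
$$
In degree $\ell$ the adjoint of $a_j$ is $a_j^*v=(2\ell+n-2)z_jv-|z|^2\partial_jv$. It follows that
\begin{equation}\label{algebra}
\begin{gathered}
{}[a_i,a_j^*]=(2N+n-2)\delta_{ij}+2(z_j\partial_i-z_i\partial_j),\qquad[N,a_j^*]=a_j^*,\\
\sum a_j^*a_j^*=0,\qquad N_+^2\le\sum a_ja_j^*\le CN_+^2.
\end{gathered}
\end{equation}
Let $\nabla$ be the Levi-Civita derivative in $y$ of functions on the sphere bundle. The operator $N$ and the tensor $(a_j)$ are parallel. The curvature of $\nabla$ acts by rotations, so it is $O(\ell)$ in degree $\ell$. We write $|\cdot|$ for the norm on one sphere and $\|\cdot\|$ for its $L^2$-norm in $y$.

Suppose that $K(x,y)$ is defined for $x\notin\overline B(y,r(y)/2)$. For a solution $u$ near $\overline B(y,r(y))$ put $\tilde u(y,z)=u(\exp_y(r(y)z))$, $|z|=1$. Green's formula and the Dirichlet problem in this small ball give a smooth matrix function $\mu$ on the sphere bundle such that
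\begin{equation}\label{mu}
Tu(y)=(\mu(y),\tilde u(y)).
\end{equation}

We now derive an equation for $\mu$. In the coordinate $z$ the equation $P_1u=0$ reads $(\Delta_0+O(r^2)\partial^2+O(r)\partial+O(r^2))u=0$ on the unit ball. Its Dirichlet-to-Neumann map $\tilde u\mapsto z\cdot\partial_zu$ is a pseudodifferential operator with scalar principal symbol which depends smoothly on $(y,r)$. Hence it equals $N+r\Psi^0+r^2\Psi^1$, where $\Psi^k$ stands for a bounded smooth family of order $k$. Moving the centre along $e_j$ with parallel $z$ and fixed radius produces the Jacobi field $r^{-1}(\partial_{z_j}+O(r^2)\partial_z)$. Varying the radius adds $-\psi_jz\cdot\partial_z$, where $\psi_j=e_j\psi$. Differentiating~\eqref{mu} we obtain $e_jTu=(Z_j\mu,\tilde u)$ with
$$
Z_j=\nabla_j+r^{-1}a_j^*-\psi_jN+E_j+rE_j'.
$$
Here $E_j$ has order $0$, $E_j'$ has order $1$ and scalar principal symbol, and their $k$-th derivatives in $y$ are $O(\tau^k)$. The traces $\tilde u(y)$ are dense and $P_2Tu=0$. Therefore $f=r^m\mu$ satisfies
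\begin{equation}\label{B}
\mB f=0,\qquad\mB=r^{m+1}\Bigl(\sum(\delta^{ij}+h^{ij})Z_iZ_j+\sum b^jZ_j+c\Bigr)r^{-m},
\end{equation}
with matrices $b^j(y),c(y)$ bounded in $C^\infty$.

Let $f_{\le m}$ denote the part of $f$ of degree at most $m$. The following is the main estimate. It is a weighted relative of the Pestov identity, cf.~\cite{PSU}, and plays the role of the angular estimate of~\cite{O1,O2}.

\begin{lemma}\label{estimate}
Suppose that $|\partial^\beta h|\le r^{5/3}$ on $\Omega'$ for $|\beta|\le6$. If $\tau$ is large, then every smooth $f$ with compact support over $\Omega'$ satisfies
$$
\tau\|f\|^2\le C\|\mB f\|^2+C\tau\|f_{\le m}\|^2.
$$
\end{lemma}
\begin{proof}
Put $L_j=\nabla_j-(N-m)\psi_j$, $\mX=\sum a_j^*L_j$ and
$$
G=\tau\|N_+^{3/2}f\|^2+\tau^{-1}\|N_+^{1/2}\nabla f\|^2.
$$
We first prove that
\begin{equation}\label{positive}
\|\mX f\|^2-\|r\mX^*r^{-1}f\|^2\ge cG-C\tau\|f_{\le m}\|^2.
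\end{equation}
Both sides split according to degree, so let $f$ have degree $\ell$. Put $V_j=(\nabla_j+(\ell-m)\psi_j)f$. Then $r\mX^*r^{-1}f=-\sum a_jV_j$. Integrating by parts twice in $\|\mX f\|^2$, we find that the left hand side of~\eqref{positive} equals
\begin{equation}\label{identity}
\mathcal I+2(\ell-m)\sum\int\nabla^2_{ij}\psi\,(a_i^*f,a_j^*f)+O\bigl((\ell+1)^3\bigr)\|f\|^2,
\end{equation}
where $\mathcal I=\sum\int([a_i,a_j^*]V_i,V_j)$ and the last term comes from the curvature of $\nabla$.

We need two bounds for $\mathcal I$. In a fixed degree our inner product is proportional to the Fischer product, in which $z_j$ is adjoint to $\partial_j$. In that product $\sum(z_j\partial_iV_i,V_j)=|\sum\partial_iV_i|^2\ge0$, and
$$
\sum(z_i\partial_jV_i,V_j)=\sum(\partial_jV_i,\partial_iV_j)\le\sum|\partial_jV_i|^2=\ell\sum|V_i|^2.
$$
So $\mathcal I\ge0$ by~\eqref{algebra}. On the other hand, $z_j\partial_i-z_i\partial_j$ is skew in $i,j$. Hence its pairing with $\nabla_if,\nabla_jf$ becomes a curvature term after integration by parts, and
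$$
\mathcal I\ge\tfrac14(\ell+1)\|\nabla f\|^2-C\tau^2(\ell+1)^3\|f\|^2.
$$
Insert this into the inequality $\mathcal I\ge c_1\tau^{-1}\mathcal I$, with $c_1>0$ small. For $\ell>m$ the middle term of~\eqref{identity} is at least $c\tau(\ell+1)^3\|f\|^2$ and absorbs the errors. For $\ell\le m$ this term and the errors are $O(\tau)\|f\|^2$. This proves~\eqref{positive}.

Write $\mathsf O^k(\alpha)$ for a family of operators of order $k$ on the spheres, with scalar principal symbol, which is $O(r^\alpha)$ together with five derivatives in $y$. By~\eqref{algebra}, $r^{-1}a_i^*$ commutes with $L_j$ up to derivatives of the frame, and the term $r^{-2}\sum a_j^*a_j^*$ in $\sum Z_j^2$ vanishes. Expanding~\eqref{B} and using $\tau\le2r^{-1/100}$, we get
$$
\mB=Qr^{-1}+\mathcal E,\qquad Q=2\mX r+\mY.
$$
Here $\mathcal E$ collects $b^ja_j^*$, $a_j^*E_j+E_ja_j^*$ and the frame terms, so $\|\mathcal Ef\|^2\le C\|N_+f\|^2\le CG/\tau$. The other two terms have the form
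\begin{align*}
\mX r&=\textstyle\sum\mathsf O^1(0.9)\,\partial_{y_i}+\mathsf O^2(0.9),\\
\mY&=\operatorname{div}_y\bigl(r^2(g^{-1}+h)d_y\bigr)+\textstyle\sum\mathsf O^1(1.5)\,\partial_{y_i}+\mathsf O^2(1.5).
\end{align*}
The first term of $\mY$ is symmetric and its coefficients are scalar functions of $y$. A commutator of operators on the sphere with scalar principal symbols drops one order. Therefore
$$
\mathcal R:=[Q^*,Q]-4[(\mX r)^*,\mX r]=\sum_{|\beta|\le2}\mathcal R_\beta\partial_y^\beta,
$$
where $\mathcal R_\beta$ has order $3-|\beta|$ and is $O(r^{2.4})$ together with its first derivatives. Put $w=f/r$. After one integration by parts,
$$
\Bigl|\int(\mathcal Rw,w)\Bigr|\le C\|r^{1.2}N_+^{3/2}w\|^2+C\|r^{1.2}N_+^{1/2}\nabla w\|^2\le C\tau(\max r)^{0.4}G\le CG/\tau.
$$
Finally, $\|Qw\|^2\ge\|Qw\|^2-\|Q^*w\|^2$. This difference is $\int(\mathcal Rw,w)$ plus four times the left hand side of~\eqref{positive}. For large $\tau$ we conclude that $G\le C\|\mB f\|^2+C\tau\|f_{\le m}\|^2$.
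\end{proof}

\subsection{Shrinking the spheres}\label{induction}
Put $\tau_\nu=1.1^\nu\tau_0$, $s_0=1/4$ and $s_{\nu+1}=s_\nu+\tau_\nu^{-1/2}$. We take $\tau_0$ large, so that all $s_\nu<1/2$. Let $r_\nu$ be given by~\eqref{radius} with these parameters, let $\mu_\nu$ be the corresponding density, and put $\Omega_\nu=\{|y|>3/4,\ |y|^{-2}>s_\nu\}$. We prove the following by induction.

\medskip
\noindent$(\mathrm H_\nu)$\quad For $y\in\Omega_\nu$ the kernel $K$ extends to all $x\in B_6\setminus\overline B(y,r_\nu(y)/2)$, and $\|r_\nu^m\mu_\nu\|_{\Omega_\nu}\le\tau_\nu$.
\medskip

The constants in the inductive step do not depend on $\nu$, $\tau_0$ or $\eps$. So we may fix $\tau_0$ first and then choose $\eps$ to ensure $(\mathrm H_0)$. The extension in $(\mathrm H_0)$ is given by Section~\ref{first}. As $\eps\to0$, the density $\mu_0$ stays bounded in $C^\infty$ and converges to the density representing $\mathsf s(\partial)$. For the latter, $r_0^m\mu_0$ is bounded independently of $\tau_0$. This gives $(\mathrm H_0)$.

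Assume $(\mathrm H_\nu)$, and let $\tau,s,r,\Omega'$ refer to the index $\nu+1$. Note that $r\ge r_\nu^{1.1}$. In the {\em outer strip} $\bigl||y|^{-2}-s\bigr|\le3/\tau$ one has
\begin{equation}\label{strip}
r\ge e^{-3}\tau^{-\gamma},\qquad r_\nu\le e^{-\sqrt{\tau_\nu}}.
\end{equation}

{\em Step 1. The conformal classes are close.} Let $u\in\mV_{m+3}$ have norm $1$ and put $v=Tu-\mD u$. Then $v(y)=T(u-u^y)(y)$, where $u^y\in\mV_{m+1}$ has the same $(m+1)$-jet at $y$ as $u$. By~\eqref{mu},
$$
|v|\le Cr_\nu^2\,|r_\nu^m\mu_\nu|.
$$
Also, $v$ is bounded in $C^\infty$. Let $y\in\Omega'$, $|y|\ge1$, and put $\varrho=r_\nu(y)^{1/\gamma}\le1/\tau_\nu$. The ball $B(y,\varrho)$ lies in $\Omega_\nu$, and $r_\nu$ varies on it by a bounded factor. So $(\mathrm H_\nu)$ gives $\|v\|_{B(y,\varrho)}\le Cr_\nu^2/\varrho$. By interpolation, for $|\beta|=k$,
\begin{equation}\label{small}
|\partial^\beta v(y)|\le C\varrho^{-k-n/2}\|v\|_{B(y,\varrho)}+C\varrho^{2\gamma}\|v\|_{C^{k+2\gamma}}\le Cr_\nu(y)^{1.9},
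\end{equation}
provided that $\gamma\ge10(k+1+n/2)$.

Since $P_2\mD u=-P_2v$, the coefficients of the normal form of $P_2\mD$ with respect to $P_1$ satisfy the same bound, with two derivatives fewer. The part of order $m+2$ gives
\begin{equation}\label{moment}
[g_2^{ij}\zeta_i\zeta_j]\,c_m+2g_2^{ij}\zeta_j\partial_ic_{m+1}+\mathsf b\,c_{m+1}=O(r_\nu^{1.9}).
\end{equation}
Here $[\,\cdot\,]$ is the class in $R_2$, and $\mathsf b(y)$ is a linear map which tends to $0$ in $C^\infty$ as $\eps\to0$. Project~\eqref{moment} along $R_2c_m$ onto a fixed complement of $R_2\mathsf s$. The result is a first order system for $c_{m+1}\in\mathcal W$ alone.

Its limit satisfies the assumption of Lemma~\ref{finite}. Indeed, suppose that $(\xi\cdot\zeta)c=\mathsf q\,\mathsf s$ on the null cone, where $\xi\in\mathbb C^n\setminus0$, $c\in\mathcal W\otimes\mathbb C$ and $\mathsf q$ is a scalar quadratic form. By (ii), $\mathsf q/(\xi\cdot\zeta)$ is regular on the cone away from the origin. So it is a section of $\mathcal O(1)$ on a smooth quadric of positive dimension, that is, a linear form. Thus $c\in R_1\mathsf s\otimes\mathbb C$, and $c=0$.

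Take $k_0\ge7$ as in Lemma~\ref{finite}, and fix $\gamma$ so that~\eqref{small} holds for $k\le k_0+2$. Apply the lemma on radial segments starting at $|y|=1$, along which $r_\nu$ increases. We get $c_{m+1}=O(r_\nu^{1.9})$ with seven derivatives. Then~\eqref{moment} bounds $[g_2^{ij}\zeta_i\zeta_j]$, and hence $h$:
\begin{equation}\label{hsmall}
|\partial^\beta h|\le Cr_\nu^{1.9}\le r^{5/3}\quad\text{on }\Omega',\qquad|\beta|\le6.
\end{equation}

{\em Step 2. The kernel extends.} The sectional curvature of $\hat g=r^{-2}g$ on a plane $\pi$ is
$$
r^2\bigl(\sec_g\pi-\operatorname{tr}_\pi\nabla^2\psi-|(\nabla\psi)^{\perp\pi}|^2\bigr)\le-\tau r^2.
$$
Let $F$ be the distance function of $\hat g$, and put
$$
Z=\{y\in\Omega',\ 0<d_g(x,y)<2r_\nu(y)\},\qquad\mS=Z\cap\{|y|\ge1,\ d_g(x,y)\le r_\nu(y)/2\}.
$$
The function $r$ varies on the scale $1/\tau$, which is much larger than $r_\nu$. Hence $F$ is smooth on $Z$, the ratio of $F$ to $d_g(x,y)/r(y)$ is close to $1$, and $F$ increases along $g$-geodesics issuing from $y$. This gives condition (ii) of Lemma~\ref{sweep}. By~\eqref{strip}, the set $\mS\cap\{F\ge1/4\}$ is compact. By~\eqref{hsmall}, the metric $\hat g'=r^{-2}(g^{-1}+h)^{-1}$ satisfies $|\hat g'-\hat g|\le Cr^{5/3}$ and $|\nabla\hat g'|\le C\tau r^{8/3}$ with respect to $\hat g$. So Lemma~\ref{distance} applies with $\kappa=\tau r(y)^2/2$. Lemma~\ref{sweep} now extends $K$ to $d_g(x,y)>r(y)/3$, $y\in\Omega'$.

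{\em Step 3. The new density is bounded.} Put $f=r^m\mu_{\nu+1}$. For a harmonic polynomial $v$ of degree $\ell\le m$ there is a bounded $u\in\mV_m$ with $u(\exp_yz)=v(z)+O(|z|^{\ell+1})$. Inserting it in~\eqref{mu} gives
\begin{equation}\label{low}
|f_{\le m}|\le C+Cr|f|.
\end{equation}
Choose a cut-off $\chi(y)$ equal to $1$ on $\Omega_{\nu+1}$ and supported in $\{|y|>2/3,\ |y|^{-2}>s-1/\tau\}$, with $k$-th derivatives $O(\tau^k)$. We claim that
\begin{equation}\label{ends}
|N_+f|+r|\nabla f|\le C\quad\text{on }\operatorname{supp}d\chi.
\end{equation}

Fix $y\in\operatorname{supp}d\chi$, put $r=r(y)$, and let $u$ be a solution with $|u|\le1$ on $B(y,r/2)$. If $|y|\le3/4$, then $T=D$, so $r^mTu$ is bounded on $B(y,r/3)$. Otherwise $B(y,r/3)$ lies in the outer strip. For $y'$ in this ball, subtract from $u$ the element of $\mV_m$ with the same $m$-jet at $y'$. That element has norm $O(r^{-m})$, and the remainder is $O((r_\nu/r)^{m+1})$ on $B(y',2r_\nu)$. Hence
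$$
r^m|Tu(y')|\le C+C(r_\nu/r)\,|r_\nu^m\mu_\nu(y')|.
$$
By $(\mathrm H_\nu)$ and~\eqref{strip}, the mean square of the right hand side over $B(y,r/3)$ is bounded. In both cases interior estimates for $P_2$ give $r^m|Tu(y)|+r^{m+1}|dTu(y)|\le C$. The supremum of a solution over $B(y,r/2)$ is controlled by any negative Sobolev norm of $\tilde u(y)$. Therefore $r^m\mu_{\nu+1}$ and $r^{m+1}Z_j\mu_{\nu+1}$ are bounded in every Sobolev norm on the sphere. This proves~\eqref{ends}.

By~\eqref{B} and~\eqref{ends}, $\|\mB(\chi f)\|=\|[\mB,\chi]f\|\le C\tau$. Lemma~\ref{estimate} and~\eqref{low} give
$$
\|\chi f\|^2\le C\tau+C\|r\chi f\|^2,
$$
so $\|\chi f\|^2\le C\tau\le\tau^2$. This proves $(\mathrm H_{\nu+1})$.

\smallskip
On $\{1\le|y|<\sqrt2\}$ one has $r_\nu\to0$. By Step 1, $h=0$ and $c_{m+1}=0$ on $B_{\sqrt2}$, and $Tu=\mD u$ there for $u\in\mV_{m+3}$. So $\mD$ has order $m$ and the normal form of $P_2\mD$ vanishes. Since $o\in B_{\sqrt2}$, Theorem~\ref{Continuation} is proved.\qed

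\section{Proof of Theorem~\ref{Calderon}}\label{proofC}

We call a local diffeomorphism an {\em equivalence} if it is isometric in the case $n\ne2q$, and conformal in the case $n=2q$. Equivalences preserve the $L^2$-product of $q$-forms and the equations $dF=0=\delta F$ on $q$-forms. We first identify the output of Theorem~\ref{Continuation} for $D=d\delta$.

\begin{lemma}\label{identify}
Let $g_2=e^{2\varphi}g_1$ near $o\in\partial U$, with $\varphi=0$ on $U$. Suppose that a second order operator $\mD$ sends $g_1$-harmonic $q$-forms $u$ to $g_2$-harmonic forms, and that $\mD u=d\delta u$ on $U$. Then $(n-2q)\varphi=0$ near $o$.
\end{lemma}
\begin{proof}
We work in a small ball $V$ about $o$, and $\delta,\Delta,*$ refer to $g_1$. For harmonic $u$ put $F=d\delta u=-\delta du$. This form is closed and coclosed.

We claim that $F(x)=0$ implies $\mD u(x)=0$. Near $x$ write $u=\Delta w$, so that $u=dv_1+\delta v_2$ with $v_1=\delta w$, $v_2=dw$. Since $d\Delta v_1=F$ and $\delta\Delta v_2=-F$, there are a closed form $\theta_1$ and a coclosed form $\theta_2$ on $V$ with the same $1$-jets at $x$ as $\Delta v_1$ and $\Delta v_2$. By Section~\ref{Laplace} we can solve $\Delta v_i'=\theta_i$ on $V$ so that $v_i'$ and $v_i$ have the same $3$-jet at $x$. The form $u'=dv_1'+\delta v_2'$ is harmonic, has the same $2$-jet as $u$, and satisfies $d\delta u'=0$. So $\mD u'$ vanishes on $U\cap V$, hence on $V$. The claim follows.

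Let $\zeta$ be a complex null covector at $x$. In normal coordinates $z$ we may give $u$ the leading term $(\zeta\cdot z)^2\theta$ or $(\zeta\cdot z)^3\theta$. The first choice makes $F(x)$ a non-zero multiple of $\eta=\zeta\wedge i_\zeta\theta$. Such forms span $\bigwedge^q\mathbb C^n$, by the algebra in Lemma~\ref{eval}(a). So $F(x)$ is arbitrary, and $\mD u=\Theta F$ for a smooth endomorphism $\Theta$ equal to $1$ on $U$. The differential and the $g_2$-codifferential of $\mD u$ are $g_2$-harmonic and vanish on $U$. With $a=e^{(n-2q)\varphi}$, this gives
\begin{equation}\label{two}
d(\Theta F)=0,\qquad\delta(a\Theta F)=0.
\end{equation}
The second choice of $u$ now yields $\zeta\wedge\Theta\eta=0=i_\zeta\Theta\eta$. Here $\eta$ ranges over the image of $\zeta\wedge i_\zeta$, which consists of all forms with $\zeta\wedge\eta=0=i_\zeta\eta$.

Let $q\le n/2$ and let $\zeta_1,\ldots,\zeta_q$ span an isotropic subspace. Applying the above to $\eta=\zeta_1\wedge\dots\wedge\zeta_q$ and to each $\zeta_j$, we see that $\eta$ is an eigenvector of $\Theta$. The eigenvalue is constant on each component of the isotropic Grassmannian. For $q<n/2$ there is one component and these forms span $\bigwedge^q\mathbb C^n$, so $\Theta$ is a scalar $\alpha$. The Hodge star gives the same for $q>n/2$. For $q=n/2$ the two components span the two eigenspaces of $*$, so $\Theta=\alpha+\beta*$.

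The first equation in~\eqref{two} becomes $d\alpha\wedge F+d\beta\wedge*F=0$, where $\beta=0$ unless $n=2q\ge4$. Take for $F(x)$ a monomial in an orthonormal coframe. The two terms then have no monomial in common, so $d\alpha=d\beta=0$ and $\Theta=1$. The second equation gives $i_{\nabla a}F=0$ for all $F$. Hence $a=1$.
\end{proof}

The next proposition is stated so that it applies in Section~\ref{proofE} as well. Its use of a maximal matching goes back to~\cite{LU}, see also~\cite{O2,JW}.

\begin{proposition}\label{global}
Let $X_1$ be the interior of a compact connected Riemannian manifold with boundary, and let $X_2$ be any connected Riemannian manifold without boundary. Let $W$ be a nonempty open subset of both, identified by an equivalence, and let $W_0\Subset W$ be a ball. Suppose that $\Pi_1f=\Pi_2f$ on $W$ for all $f\in\Omega^q_c(W_0)$. Then the identity of $W$ extends to an injective equivalence $\Phi\colon X_2\to X_1$ such that
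\begin{equation}\label{match}
\Phi^*\Pi_1f=\Pi_2f,\qquad f\in\Omega^q_c(W_0).
\end{equation}
\end{proposition}
\begin{proof}
Call an equivalence from an open subset of $X_2$ to $X_1$ a matching if it satisfies~\eqref{match}. For a matching one has $\ker e_{\Phi(y)}=\ker e_y$. By Lemma~\ref{eval}(a), distinct points of the same manifold have distinct kernels. So all matchings glue to a single injective matching $\Phi$. Let $O$ be the component of its domain containing $\overline W_0$, and identify $O$ with its image. For $f\in\Omega_c^q(O)$ the form $\Pi_1f-\Pi_2f$ is closed and coclosed on $O$. It vanishes on $W_0$ by the symmetry of $\Pi_i$, hence on $O$. Thus the two kernels agree on $O\times O$.

Suppose that $O\ne X_2$. Then there are a coordinate ball $U\subset O$ with compact closure in $X_2$ and a point $o\in\partial U\setminus O$. By Lemma~\ref{eval} there are finitely many $f_k\in\Omega_c^q(W_0)$ such that the functions $w_i=\sum_k|\Pi_if_k|^2$ are positive on $\overline X_1$ and on $\overline U$ respectively. Since $\Phi$ is conformal, \eqref{match} gives
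\begin{equation}\label{normalised}
\Phi^*\bigl(w_1^{1/q}g_1\bigr)=w_2^{1/q}g_2.
\end{equation}
So $\Phi|_U$ is Lipschitz and has a limit $x_0\in\overline X_1$ at $o$. Along a sequence, $d\Phi$ converges to a linear isomorphism relating $e_{x_0}$ to $e_o$. Hence $e_{x_0}$ is onto, and $x_0\in X_1$ by Lemma~\ref{eval}(b). Also $x_0\notin\overline W_0$, since otherwise the equality of kernels would give $o=x_0\in O$.

A local isometry satisfies an equation expressing $\partial^2\Phi$ through $\Phi$, $\partial\Phi$ and the Christoffel symbols. By~\eqref{normalised}, all derivatives of $\Phi|_U$ are therefore bounded near $o$. Extend it to a diffeomorphism near $o$, and use this to identify neighbourhoods of $o$ and $x_0$. If $n=2q$, replace $g_i$ there by $w_i^{1/q}g_i$. Now $g_1=g_2$ on $U$.

Apply Theorem~\ref{Continuation} with $P_i=-\Delta_{g_i}$, $D=-d\delta_{g_1}$ and $m=2$. Let $K(x,y)$ be the kernel of $\Pi_1$ for $y\in U$ and that of $\Pi_2$ for $x\in U$, where $x$ is the variable of integration. Condition (ii) holds because $1\le q\le n-1$, and (iii) follows from~\eqref{Pi}. Together with Lemma~\ref{identify}, the theorem extends $\Phi|_U$ to an equivalence on a ball about $o$. On this ball both sides of~\eqref{match} are closed and coclosed, and they agree on $U$. So the extension is a matching, which contradicts $o\notin O$.
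\end{proof}

To start the continuation we use boundary determination.

\begin{theorem}[Jin, Wang {\cite[Theorem 1.1]{JW}}]\label{jets}
Let $\Gamma$ be a connected open subset of $\partial M_1$ and $\partial M_2$ on which $\Lambda_1-\Lambda_2$ is a smoothing operator. Then the identity of $\Gamma$ extends to an identification of collars under which $e^{2\varphi}g_1$ and $g_2$ have the same Taylor series along $\Gamma$. Here $\varphi$ is smooth, $\varphi|_\Gamma=0$, and $\varphi\equiv0$ unless $n=2p+2$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{Calderon}]
Let $\eta\in C_c^\infty(\Gamma)$ be small, non-negative and not identically zero, and let $t\ge0$ be the collar coordinate. By Theorem~\ref{jets} we may assume that $g_1$ and $g_2$ have the same Taylor series along $\Gamma$ near $\operatorname{supp}\eta$. So they have a common smooth extension to $t<0$ there. Attach the closure of $W=\{-\eta<t<0\}$ to each $M_i$. We obtain smooth compact manifolds with interiors $X_i$.

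Let $f\in\Omega^q_c(W)$ and write $\Pi_1f=d\omega_1$ as in Lemma~\ref{eval}(b). The pull-back $\phi$ of $\omega_1$ to $\partial M_1$ lies in $\Omega_c^p(\Gamma)$, and $\delta d\omega_1=0$ on $M_1$. Define $\omega_2$ to be $\omega_1$ on $W$ and the coclosed harmonic extension of $\phi$ on $M_2$. The tangential traces of $\omega_2$ match across $\{t=0,\ \eta>0\}$ and vanish on $\partial X_2$. Hence $d\omega_2$ lies in the closure of $d\Omega_c^p(X_2)$. The normal traces of $d\omega_2$ match because $\Lambda_1\phi=\Lambda_2\phi$, so $\delta d\omega_2=\delta f$ on $X_2$. Therefore $\Pi_2f=d\omega_2$, which equals $\Pi_1f$ on $W$.

Apply Proposition~\ref{global} in both directions. The two maps preserve the kernels of the $e_x$, so they are mutually inverse. Choose the $f_k$ so that $w_i>0$ on $\overline X_i$ for both $i$. By~\eqref{normalised}, $\Phi$ is an isometry between the interiors of two compact Riemannian manifolds, so it extends to a diffeomorphism of these manifolds. It is the identity on $W$. Hence it restricts to an equivalence $M_2\to M_1$ fixing $\{\eta>0\}$ pointwise.

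Two equivalences which agree on an open piece of the boundary coincide. Indeed, their conformal factors agree on that piece, and so do the normal derivatives of these factors, by the transformation law of mean curvature. So the maps have the same $2$-jets there, and for $n\ge3$ a conformal map is determined by its $2$-jet at a point. Thus $\Phi$ does not change when the set $\{\eta>0\}$ is enlarged, and it fixes all of $\Gamma$. Its conformal factor is $1$ on $\Gamma$, since the two boundary metrics agree there.
\end{proof}

\section{Proof of Theorem~\ref{Equality}}\label{proofE}

The following proposition allows us to pass from eigenvalues to the operator. Identity~\eqref{Hilbert} in its proof is a form of the Hilbert transform of~\cite{BS}.

\begin{proposition}\label{product}
Let $b_{p+1}=b_{p'+1}=0$. Then $\Lambda$ vanishes on closed $p$-forms, and for every $m$
\begin{equation}\label{HPS}
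\prod_{k=1}^m\sigma_k^{(p)}\sigma_k^{(p')}\le\prod_{k=1}^m\lambda_k^{(p)}.
\end{equation}
Let $\phi_k$ be any orthonormal basis of coexact $p$-forms on $\Sigma$ with $\Delta\phi_k=\lambda_k^{(p)}\phi_k$. If equality holds for all $m$, then $\Lambda\phi_k=\sigma_k^{(p)}\phi_k$ for all $k$.
\end{proposition}
\begin{proof}
By duality, $H^{p+1}(M,\Sigma)=H^{p'+1}(M,\Sigma)=0$. By~\cite[Section 3]{K}, in degrees $p$ and $p'$ the operator $\Lambda$ then vanishes on closed forms and is a bijection on smooth coexact forms. Denote these two bijections by $\Lambda$ and $\Lambda'$. On coexact $p$-forms of $\Sigma$ write $*d=JA$, where $A=\sqrt\Delta$ and $J$ is unitary onto coexact $p'$-forms.

Let $\omega$ be the coclosed harmonic extension of a coexact form $\phi$. The form $*d\omega$ is closed, so it equals $d\omega'$, and $\delta d\omega'=0$. Let $\phi'$ be the coexact part of $i^*\omega'$. Then $\Lambda'\phi'=\pm*d\phi$ and $\Lambda\phi=\pm*d\phi'$. Put $\Lambda''=J^*\Lambda'J$. Positivity fixes the sign, and we obtain
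\begin{equation}\label{Hilbert}
\Lambda=A(\Lambda'')^{-1}A.
\end{equation}
Hence $\|\Lambda^{-1/2}\phi\|=\|(\Lambda'')^{1/2}A^{-1}\phi\|$, that is, $A^{-1}=(\Lambda'')^{-1/2}V\Lambda^{-1/2}$ for an isometry $V$. Horn's inequality~\cite[Chapter II]{GK} says that the product of the $m$ largest singular values of a compact operator is submultiplicative. This gives~\eqref{HPS}.

In the case of equality, $\sigma_k^{(p)}\sigma_k^{(p')}=\lambda_k^{(p)}$ for all $k$. Suppose that $\phi_1,\ldots,\phi_{k-1}$ are eigenforms of both $\Lambda$ and $\Lambda''$ for their first $k-1$ eigenvalues. By~\eqref{Hilbert},
$$
\sigma_k^{(p)}\le\langle\Lambda\phi_k,\phi_k\rangle=\lambda_k^{(p)}\langle(\Lambda'')^{-1}\phi_k,\phi_k\rangle\le\lambda_k^{(p)}/\sigma_k^{(p')}=\sigma_k^{(p)}.
$$
So $\phi_k$ is an eigenform of both operators for their $k$-th eigenvalues. Induction completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Equality}]
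Here $p'=p$, so~\eqref{HPSmid} is~\eqref{HPS}. For a Euclidean ball equality holds by~\cite[Section 8]{K}, and it persists under the conformal changes in the statement.

Conversely, suppose that equality holds for all $m$. By Proposition~\ref{product}, $\Lambda=\sqrt{\delta d}$ on $\Omega^p(\Sigma)$. This is the Dirichlet-to-Neumann map of a half-infinite cylinder, and we compare $M$ with that cylinder.

Let $\Sigma_0$ be a component of $\Sigma$. By separation of variables, the operator $\Lambda$ of $\Sigma_0\times[0,1]$ differs from $\sqrt{\delta d}$ on $\Sigma_0\times\{0\}$ by a smoothing operator. By Theorem~\ref{jets}, after a conformal change with factor $1$ on $\Sigma$ the metric of $M$ is a product to infinite order along $\Sigma_0$. Attach $\Sigma_0\times[-1,0]$ to $M$ and let $X_1$ be the interior of the result. Put $W=\Sigma_0\times(-1,0)$ and $X_2=\Sigma_0\times(-1,\infty)$.

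Repeat the gluing in the proof of Theorem~\ref{Calderon} with $\omega_2=e^{-t\sqrt{\delta d}}\phi$ for $t>0$. Multiplying $\omega_2$ by a cut-off $\chi(t/L)$ changes $d\omega_2$ by $O(L^{-1/2})$ in $L^2$, so $d\omega_2$ still lies in the closure of $d\Omega^p_c(X_2)$. Thus $\Pi_2f=d\omega_2$ equals $\Pi_1f$ on $W$, and it decays exponentially in $t$. Proposition~\ref{global} gives a conformal embedding
$$
\Phi\colon\Sigma_0\times[0,\infty)\to M
$$
equal to the identity on $\Sigma_0$. By~\eqref{normalised} its conformal factor decays exponentially. Hence the slices $\Phi(\Sigma_0\times\{t\})$ converge to a point $x_\infty$. The image of $\Phi$ is open and closed in $M\setminus\{x_\infty\}$, so it is all of this set. In particular, $\Sigma=\Sigma_0$ and $x_\infty$ is an interior point.

The $L^{n/2}$-norm of the Weyl tensor is conformally invariant, so it is finite on the cylinder. By translation invariance the Weyl tensor vanishes. Since $n\ge4$, this means that $\Sigma$ has constant curvature. A small punctured ball about $x_\infty$ is simply connected and contains a slice, so $\Sigma$ is simply connected. Thus $\Sigma$ is a round sphere. The cylinder is then conformal to a punctured Euclidean ball by a map which is isometric on the boundary. Finally, $M$ is conformally flat near $x_\infty$ by continuity of the Weyl tensor. By Liouville's theorem, $\Phi$ extends across the puncture as a conformal diffeomorphism.
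\end{proof}

\section{Proof of Theorem~\ref{Ball}}\label{proofB}

The idea is that~\eqref{HPS} compares the Hodge spectrum of the unknown boundary with that of the sphere. The resulting inequalities between heat invariants can only hold if they are equalities.

\subsection{Eigenvalues of a rotationally symmetric ball}
Rescale $B$ and $M$ so that $\partial B=\{r=R\}$ is the unit sphere $\Sph$. By separation of variables, a coexact eigenform of $\Sph$ of degree $p$ with eigenvalue $\lambda$ is an eigenform of $\Lambda_B$ with eigenvalue
$$
s_p(\lambda)=\inf_{u(R)=1}\int_0^R\bigl(u'^2+\lambda f^{-2}u^2\bigr)f^{n-1-2p}\,dr.
$$
This is non-decreasing in $\lambda$, and $s_p(\lambda)s_{p'}(\lambda)=\lambda$ by~\eqref{Hilbert}. Hence
\begin{equation}\label{balleq}
\sigma_k^{(p)}(B)\,\sigma_k^{(p')}(B)=\lambda_k^{(p)}(\Sph)\qquad\text{for all }k,p.
\end{equation}
Proposition~\ref{product} applied to $M$ now gives
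\begin{equation}\label{compare}
\prod_{k=1}^m\lambda_k^{(p)}(\Sph)\le\prod_{k=1}^m\lambda_k^{(p)}(\Sigma)\qquad\text{for all }m,p.
\end{equation}

\subsection{The boundary is round}
By Lefschetz duality, $\Sigma$ has the Betti numbers of $\Sph$. In particular it is connected. By Weyl's law for $\sigma_k^{(0)}$, it has the same volume as $\Sph$.

Let $n=3$, or let $n=4$ under the extra assumption. Then $\Sigma$ is conformal to $\Sph$. Among such metrics of given volume, the round one is the unique maximiser of $\lambda_1^{(0)}$ up to isometry~\cite{He,EI}. So~\eqref{compare} with $m=1$, $p=0$ shows that $\Sigma$ is isometric to $\Sph$.

Now let $l=n-1\ge4$. By Weyl's majorisation lemma~\cite[Chapter II]{GK}, \eqref{compare} implies
$$
\sum_kG\bigl(-\log\lambda_k^{(p)}(\Sigma)\bigr)\le\sum_kG\bigl(-\log\lambda_k^{(p)}(\Sph)\bigr)
$$
for every non-negative increasing convex function $G$. Take $G(x)=\int_t^\infty\exp(-se^{-x})\,ds/s$, whose derivative $\exp(-te^{-x})$ is positive and increasing. For $0\le j\le l$ let $H_j(s)$ be the trace of $e^{-s\Delta}$ on all $j$-forms of $\Sigma$ minus the same trace for $\Sph$. The harmonic forms cancel, and the non-zero spectrum on $j$-forms is the union of the coexact spectra in degrees $j$ and $j-1$. Therefore, for every $z\ge0$ and $t>0$,
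\begin{equation}\label{heat}
\int_t^\infty H(s)\,\frac{ds}s\le0,\qquad H=(1+z)^{-l}\sum_{j=0}^lz^jH_j.
\end{equation}

Write $[\,\cdot\,]$ for the integral over $\Sigma$ minus the integral over $\Sph$. Put $\beta_0=\binom lj$, $\beta_1=\binom{l-2}{j-1}$, $\beta_2=\binom{l-4}{j-2}$. By Patodi's formulas~\cite{P}, $H_j(s)=(4\pi s)^{-l/2}(\alpha_0+\alpha_1s+\alpha_2s^2+O(s^3))$, where
\begin{align*}
\alpha_0&=\beta_0[1]=0,\qquad\alpha_1=\Bigl(\frac{\beta_0}6-\beta_1\Bigr)[\Scal],\\
\alpha_2&=\Bigl(\frac{\beta_0}{72}-\frac{\beta_1}6+\frac{\beta_2}2\Bigr)[\Scal^2]
+\Bigl(-\frac{\beta_0}{180}+\frac{\beta_1}2-2\beta_2\Bigr)[|\mathrm{Ric}|^2]\\
&\qquad+\Bigl(\frac{\beta_0}{180}-\frac{\beta_1}{12}+\frac{\beta_2}2\Bigr)[|\mathrm{Rm}|^2].
\end{align*}
The expansion of $H$ is obtained by replacing $(\beta_0,\beta_1,\beta_2)$ with $(1,x,x^2)$, where $x=z/(1+z)^2$ takes all values in $[0,1/4]$. Since $l\ge4$, letting $t\to0$ in~\eqref{heat} shows that the first non-zero coefficient among $\alpha_1,\alpha_2$ cannot be positive.

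The factor $1/6-x$ takes both signs, so $[\Scal]=0$. Hence $\alpha_2\le0$ for all $x$. For $x=1/20$ all three coefficients in $\alpha_2$ are positive. The manifolds $\Sigma$ and $\Sph$ have the same volume and the same total scalar curvature, so $[\Scal^2]\ge0$ by the Cauchy-Schwarz inequality. The pointwise inequalities
$$
|\mathrm{Ric}|^2\ge\frac{\Scal^2}l,\qquad|\mathrm{Rm}|^2\ge\frac{2\,\Scal^2}{l(l-1)}
$$
are equalities on $\Sph$, so the other two brackets are non-negative as well. Therefore all three vanish, and $\Sigma$ has constant curvature $1$. It is connected and has the volume of $\Sph$, so it is isometric to $\Sph$.

\subsection{End of the proof}
Identify $\Sigma$ with $\Sph$. By~\eqref{balleq}, equality holds in~\eqref{HPS} for all $m$, both for $M$ and for $B$. By Proposition~\ref{product} with $p=0$, the operators $\Lambda_M$ and $\Lambda_B$ agree on all spherical harmonics, so they coincide on functions. Theorem~\ref{Calderon} shows that $M$ is isometric to $B$.\qed

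\end{document}
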